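# Aronson estimates for all radially decreasing jump kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided heat kernel estimates, for all times and distances, for every symmetric operator on $\mathbb R^d$ with measurable coefficients whose jump kernel is comparable to a radially nonincreasing Lévy density. A uniformly elliptic diffusion part is allowed. No scaling, doubling or additional moment condition is imposed, and the constants depend only on the dimension and the ellipticity constant. In particular, one explicit formula describes the transition densities of all subordinate Brownian motions, with constants depending only on $d$. We also prove the corresponding version of Nash's continuity theorem.

## 1. Introduction

### 1.1 Setting

Let $a\ge0$. Let $j:(0,\infty)\to[0,\infty)$ be nonincreasing and right-continuous, with $\int_{\mathbb R^d}(1\wedge|z|^2)j(|z|)\,dz<\infty$ and $(a,j)\ne(0,0)$. These pairs parametrize the nontrivial isotropic unimodal Lévy processes [W], whose exponents are
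$$\psi(\xi)=a|\xi|^2+\int(1-\cos\xi\cdot z)\,j(|z|)\,dz .$$

Let $A(x)$ be a measurable symmetric matrix and $J(x,y)=J(y,x)$ a measurable kernel. Our only hypothesis is that, for some $\Lambda\ge1$,
$$\Lambda^{-1}aI\le A(x)\le\Lambda aI,\qquad \Lambda^{-1}j(\Lambda|x-y|)\le J(x,y)\le\Lambda\, j(|x-y|/\Lambda).\tag{H}$$
Let $P_t$ be the semigroup of the Dirichlet form
$$\mathcal E(f,g)=\int A\nabla f\cdot\nabla g\,dx+\frac12\iint(f(x)-f(y))(g(x)-g(y))J(x,y)\,dx\,dy$$
with domain $\mathcal F=\{f\in L^2:\int\psi|\hat f|^2<\infty\}$.

We show below that $P_t$ has an integral kernel $p_t(x,y)$, with one exception. If $a=0$ and $j(|\cdot|)$ is integrable, then $P_t$ is the sum of an integral operator and a multiplication operator. In that case $p_t$ denotes the kernel of the integral operator.

### 1.2 Previous results

For $j=0$, the Gaussian estimates are due to Aronson [A], following Nash [N]. Write $j(r)=r^{-d}/\phi_j(r)$. The main known two-sided estimates with jumps are the following.

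* **Order strictly between 0 and 2.** Here the weak scaling indices of $\phi_j$ lie in $(0,2)$. See Bass–Levin [BL], Chen–Kumagai [CK1, CK2], and Bogdan–Grzywny–Ryznar [BGR]. A diffusion part was added in [CK3]. Chen–Kim–Kumagai [CKK] treated such kernels truncated or multiplied by $e^{-r^\beta}$.
* **Order reaching 2.** Mimica [Mi] treated driftless subordinate Brownian motions for which $\phi(\lambda)-\lambda\phi'(\lambda)$ satisfies lower and upper scaling conditions, where $\phi$ is the Laplace exponent. He proposed this as a starting point for a general method. Bae–Kang–Kim–Lee [BKKL] and Chen–Kumagai–Wang [CKW] obtained estimates for measurable coefficients, also on metric measure spaces. These works assume positive lower and finite upper scaling indices, as does Murugan's recent characterization of stable-like estimates [Mu].
* **Order 0.** Grzywny–Ryznar–Trojan [GRT] obtained estimates for small times and distances, for Lévy processes whose exponent lies in a de Haan class with bounded auxiliary function. They remark that "a unified form of estimates may be difficult to discover" even among slowly varying symbols.

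### 1.3 New results

We use the standard functions
$$K(r)=\frac1{r^2}\Big(a+\int_{|z|\le r}|z|^2j(|z|)\,dz\Big),\qquad h(r)=K(r)+\int_{|z|>r}j(|z|)\,dz .$$
Define
$$q(s,\ell)=\begin{cases}1,& sK(\ell)\ge1,\\ 1\wedge s\ell^dj(\ell),& sK(\ell)<1,\end{cases}$$
$$\Pi(t,r)=\sup_{n\in\{1,2,\dots\}}e^{-n}\,q\Big(\frac tn,\frac rn\Big)^{n},\qquad F(t,R)=\sup_{r\ge R}\ r^{-d}e^{-th(r)}\,\Pi(t,r).$$

The factor $q(s,\ell)$ is the cost of a step of length $\ell$ in time $s$. The step is free if diffusion and small jumps suffice, and otherwise it requires a jump. The factor $\Pi(t,r)$ selects the best way to travel distance $r$ in equal steps. The factor $e^{-th(r)}$ is the cost of staying within distance $r$.

**Theorem A.** *Assume (H). There are positive constants $c_i$, depending only on $d$ and $\Lambda$, such that for every $t>0$ and almost every $(x,y)$, with $R=|x-y|$,*
$$c_1F(c_2t,c_3R)\le p_t(x,y)\le c_4F(c_5t,c_6R).\tag{1.1}$$
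*Moreover,*
$$c_7R^{-d}\,\Pi(t,c_8R)\,\mathbf 1_{\{th(R)\le1\}}\le p_t(x,y)\le c_9R^{-d}\,\Pi(t,c_{10}R).\tag{1.2}$$

Let $g_t(x-y)$ be the kernel for $A=aI$ and $J(x,y)=j(|x-y|)$. Applying (1.1) to both $p_t$ and $g_t$ gives Aronson's theorem with Brownian motion replaced by an arbitrary isotropic unimodal Lévy process.

**Corollary B.** *With positive constants depending only on $d$ and $\Lambda$, for every $t>0$ and almost every $(x,y)$,*
$$c_1'\,g_{c_2't}\big(c_3'(x-y)\big)\le p_t(x,y)\le c_4'\,g_{c_5't}\big(c_6'(x-y)\big).$$

**Theorem C.** *Assume (H), and suppose that $a>0$ or $j(|\cdot|)\notin L^1$. There are $C,\gamma>0$, depending only on $d$ and $\Lambda$, such that for every $f\in L^\infty$ and $t>0$, the function $P_tf$ has a continuous version satisfying*
$$|P_tf(x)-P_tf(y)|\le C\|f\|_\infty\,\big(t\,h(|x-y|)\big)^{-\gamma}.$$

To my knowledge, Theorem A is new even for subordinate Brownian motions. For a subordinator with drift $b$ and Lévy measure $\mu$, take $\Lambda=1$, $a=b$ and
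$$j(r)=\int(4\pi s)^{-d/2}e^{-r^2/4s}\,\mu(ds).$$
Then $h(r)\asymp\phi(r^{-2})$. Theorem A therefore removes all the assumptions on the subordinator in [Mi], together with the restrictions on time and distance.

With measurable coefficients, the theorem covers kernels of order zero, kernels whose order oscillates between 0 and 2, lacunary kernels, and arbitrary tails. Section 8 evaluates the formula in some cases. Continuity results related to Theorem C, for particular classes of weakly singular kernels, appear in [KM, JKW].

As in Aronson's theorem, constants inside $F$ are unavoidable, because (H) permits dilations of time and space. Thus (1.1) does not recover the exact exponential rates known for particular Lévy processes, such as those in [GRT]. We work only on $\mathbb R^d$.

### 1.4 Method

The heat kernel may be unbounded for every $t$, so we cannot start from an on-diagonal bound. Instead we write $J$ as a mixture of kernels that are nearly uniform on balls, and decompose $P_t$ according to the largest ball used.

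The main new tool is a De Giorgi iteration that needs no scaling (Lemma 3). At each scale, the larger jumps have a favourable sign. The total variance of the smaller jumps appears on both sides of the energy inequality and cancels.

We also use Meyer's decomposition [Me, BGK], symmetrization in the spirit of Talenti and of [BM], and Nash's logarithmic argument [N, FS].

## 2. Preliminaries

Constants $c,C$ depend only on $d$ and $\Lambda$ unless stated otherwise. Inequalities between functions hold almost everywhere. Semigroups are extended to $L^1$ and $L^\infty$ in the usual way. We write $B_\rho=B(0,\rho)$. Hypothesis (H) is invariant under rescaling space and time, provided $(a,j)$ is rescaled accordingly.

The function $h$ is continuous and strictly decreasing. For $0<\varepsilon\le1$, the definitions give
$$\begin{gathered}r^dj(r)\le CK(r),\qquad h(r)=2\int_r^\infty K(s)\frac{ds}s,\qquad K(\varepsilon r)\le\varepsilon^{-2}K(r),\\ h(\varepsilon r)\le\varepsilon^{-2}h(r),\qquad h(\varepsilon r)\le h(r)+\varepsilon^{-2}K(r).\end{gathered}\tag{2.1}$$

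### 2.1 Decomposition into balls

Define a measure $m$ on $(0,\infty)$ by $j(s)=\int_{(s,\infty)}|B_\rho|^{-1}m(d\rho)$, and put
$$N(r)=m((r,\infty)),\qquad V(r)=a+\frac d{d+2}\int_{(0,r]}\rho^2\,m(d\rho).$$
We allow $r=0$ only when $N(0)<\infty$. For $r>0$,
$$N(r)=\int j(|z|)\wedge j(r)\,dz,\qquad V(r)=a+\int|z|^2\big(j(|z|)-j(r)\big)_+dz.$$
Hence, for all $r,\ell>0$,
$$V(r)\le r^2K(r),\qquad \frac{V(r)}{r^2}+N(r)\le Ch(r),\qquad h(\ell)\le\frac{V(r)}{\ell^2}+N(r),\tag{2.2}$$
$$\ell^2K(\ell)\le V(r)+|B_1|\,\ell^{d+2}j(r).\tag{2.3}$$
The last inequality in (2.2) also holds for $r=0$.

Write $J(x,y)$ as a convex combination of its two bounds in (H), with a symmetric measurable weight. Inserting the formula for $j$ gives $J=\int J_\rho\,m(d\rho)$, where $J_\rho$ is symmetric and
$$\frac{\mathbf 1_{\{|x-y|<\rho/\Lambda\}}}{\Lambda|B_\rho|}\le J_\rho(x,y)\le\frac{\Lambda\mathbf 1_{\{|x-y|<\Lambda\rho\}}}{|B_\rho|}.\tag{2.4}$$

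Let $\mathcal E_\rho$ be the jump form with kernel $J_\rho$. Let $J^r=\int_{(0,r]}J_\rho\,m(d\rho)$. Let $\mathcal E^r$ be the form with coefficients $(A,J^r)$, and let $P^r_t$ be its semigroup.

By Plancherel's theorem, $\mathcal E_\rho(f,f)\asymp\int(1\wedge\rho^2|\xi|^2)|\hat f|^2$. Thus $\mathcal E$ and $\mathcal E^r$ are Dirichlet forms on $\mathcal F$, and
$$\mathcal E^r(f,f)\ge cV(r)\int(|\xi|^2\wedge r^{-2})\,|\hat f(\xi)|^2d\xi.\tag{2.5}$$
If $|\{f\ne0\}|\le|B_\ell|$, then $|\hat f|^2\le C\ell^d\|f\|_2^2$. So half of the mass of $|\hat f|^2$ lies in $\{|\xi|\ge c/\ell\}$, and
$$\mathcal E^r(f,f)\ge cV(r)\ell^{-2}\|f\|_2^2\qquad\text{if } r\le\ell \text{ and } |\{f\neq0\}|\le|B_\ell|.\tag{2.6}$$

Let $Q^r_t$ be $P^r_t$ killed at the bounded rate $\int(J-J^r)(x,y)\,dy\asymp N(r)$. Then, as positive operators,
$$e^{-CtN(r)}P^r_t\le Q^r_t\le e^{-ctN(r)}P^r_t.\tag{2.7}$$
The generator of $Q^r$ is that of $P$ minus the bounded integral operator $J-J^r$. With $Q^\infty=P$ and $J^\infty=J$, Duhamel's formula gives
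$$Q^{r'}_t-Q^r_t=\int_0^tQ^r_s\,(J^{r'}-J^r)\,Q^{r'}_{t-s}\,ds\ \ge0,\qquad r<r'\le\infty.\tag{2.8}$$

For $r>0$ we have $J-J^r\le\Lambda j(r)$, so $P_t-Q^r_t$ has a bounded kernel. As $r\downarrow0$, the operators $Q_t^r$ decrease and converge in norm to $Q^0_t$, where we set $Q^0_t=0$ if $N(0)=\infty$. Hence $P_t-Q_t^0$ has a kernel.

If $N(0)<\infty$ and $a>0$, then $Q^0_t$ has a kernel by Lemma 2 below. If $N(0)<\infty$ and $a=0$, it is a multiplication operator. This justifies the definition of $p_t$. In all cases $p_{t+s}(x,y)\ge\int p_t(x,z)p_s(z,y)\,dz$.

### 2.2 Changing constants in the formula

Let $\Pi_b$ be defined as $\Pi$, with $e^{-bn}$ in place of $e^{-n}$. It is positive, because $q(t/n,r/n)>0$ for large $n$. It is nondecreasing in $t$, and the supremum is attained.

**Lemma 1.** *Let $b\ge1$ and $\delta\in(0,1]$. There are $\varepsilon\in(0,1)$ and $C$, depending only on $d,b,\delta$, such that:*

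(a) *If $R\le\varepsilon r$, then $r^{-d}\Pi(t,r)\le CR^{-d}\Pi_b(\delta t,R)$.*

(b) *For all $\beta\in(0,1]$,*
$$r^{-d}e^{-\beta th(r)}\Pi(t,r)\le C\max_{\rho\in\{\varepsilon r,\,r\}}\rho^{-d}e^{-\beta th(\rho)}\Pi_b(\delta t,\rho).$$

*Proof.* Put $\eta=\sqrt{\delta/2}$. We first show that
$$q(\delta s,\ell')\ge c\,\delta(\ell'/\ell)^d\,q(s,\ell)\qquad\text{for }\ell'\le\eta\ell.\tag{2.9}$$
If $sK(\ell)<1$, this follows from the monotonicity of $j$. If $sK(\ell)\ge1$, then by (2.3) either $s\ell^dj(\ell')\ge1/(2|B_1|)$ or $sV(\ell')\ge\ell^2/2$. The first alternative gives (2.9) directly. The second gives $\delta sK(\ell')\ge1$, so the left side equals 1.

(a) Fix $n$, and let $\ell=r/n$ and $q=q(t/n,\ell)$. Put $n'=\lceil R/(\eta\ell)\rceil$ and $\ell'=R/n'\le\eta\ell$. If $\varepsilon\le\eta$, then $n'\le n$, so
$$q(\delta t/n',\ell')\ge c\delta(\ell'/\ell)^dq .$$
If $n'=1$, this gives $R^{-d}\Pi_b(\delta t,R)\ge c\delta e^{-b}\ell^{-d}q\ge c\delta e^{-b}r^{-d}q^n$.

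If $n'\ge2$, then $\ell'\ge\eta\ell/2$ and $n'\le2\varepsilon n/\eta$. Thus $\Pi_b(\delta t,R)\ge(c'q)^{n'}$ with $c'=c'(d,b,\delta)$. This is at least $e^{-n}q^n$ when $\varepsilon$ is small. Now take the supremum over $n$.

(b) If $\delta tK(r)\ge1$, then $\Pi_b(\delta t,r)=e^{-b}$, and we take $\rho=r$. Otherwise (2.1) gives $th(\varepsilon r)\le th(r)+\varepsilon^{-2}\delta^{-1}$. We then take $\rho=\varepsilon r$ and use (a). ∎

## 3. Spreading of the truncated semigroup

Put $\|g\|_{(r)}=\|g\|_1+r^d\|g\|_\infty$.

**Lemma 2.** *For $0\le g\in L^1\cap L^\infty$ and $r^2+tV(r)>0$,*
$$\|P^r_tg\|_\infty\le C\,(r^2+tV(r))^{-d/2}\,\|g\|_{(r)}.$$

*Proof.* Write $\mathcal E^r=\mathcal E'+\mathcal E''$. Here $\mathcal E'$ is obtained by replacing $A$ and each $J_\rho$ by one half of their lower bounds in (H) and (2.4). Both summands are Dirichlet forms on $\mathcal F$. By Kato's product formula for sums of closed forms [K], their semigroups satisfy
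$$P^r_t=\lim_{n\to\infty}(P'_{t/n}P''_{t/n})^n\qquad\text{strongly in }L^2.$$

The operator $P'_s$ is convolution with a probability measure $\nu_s$. This measure consists of a possible atom at 0 and a symmetric decreasing density [W]. In particular, $P_s'$ preserves symmetric decreasing functions.

Let $*$ denote symmetric decreasing rearrangement. For $f\ge0$ and symmetric decreasing $k$, write $f\prec k$ if $\int_Ef\le\int_{E^*}k$ for every set $E$ of finite measure. Suppose $f\prec k$.

* We have $P''_sf\prec k$. Indeed, $\int_EP_s''f=\int fP_s''\mathbf 1_E\le\int_{E^*}f^*$, because $0\le P''_s\mathbf 1_E\le1$ and $\int P''_s\mathbf 1_E\le|E|$.
* We have $P'_sf\prec P'_sk$. Indeed, the Riesz rearrangement inequality [LL, Chapter 3] gives
$$\int_EP'_sf\le\int f^*P'_s\mathbf 1_{E^*}\le\int kP'_s\mathbf 1_{E^*}=\int_{E^*}P_s'k.$$

It follows that $P^r_tg\prec P'_tg^*$, and so $\|P^r_tg\|_\infty\le\|P'_tg^*\|_\infty$.

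Choose an integrable majorant of $\mathbf 1_{B_1}$ whose Fourier transform is supported in $B_1$. The symbol of $\mathcal E'$ satisfies the lower bound in (2.5). So, for $\rho\ge r$,
$$\sup_x\nu_t(B(x,\rho))\le C\rho^d\int_{|\xi|\le1/\rho}e^{-ctV(r)|\xi|^2}d\xi\le C\rho^d\,(r^2+tV(r))^{-d/2}.$$
By the layer-cake formula, $g^*$ is at most $\|g\|_\infty\mathbf 1_{B_r}$ plus a mixture of functions $\mathbf 1_{B_\rho}$ with $\rho\ge r$. The mixture has integral at most $\|g\|_1$. The lemma follows. ∎

## 4. Displacement estimates

### 4.1 A De Giorgi iteration without scaling

**Lemma 3.** *Let $\ell>0$, $r\le\ell$ and $tV(r)\le\ell^2$. For every measurable set $E$,*
$$P^r_t\mathbf 1_E\le C\exp\big(-c\operatorname{dist}(\cdot,E)/\ell\big).$$
*Moreover, $P^r_t1=P_t1=1$ for all $r$ and $t$.*

*Proof.* By scaling, assume $\ell=1$. We prove the following claim for a large constant $L\ge2\Lambda$.

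**Claim.** *Let $u(s)=P^r_sf+\kappa$, where $f\in L^2$ and $\kappa\in\mathbb R$. Suppose that on $B_{2L}$ we have $u(0)\le0$ and $u(s)\le L$ for $s\le t$. Then $u(s)\le L/e$ on $B_1$ for $s\le t$.*

Let $\varphi(x)=|x|\wedge(4L-|x|)_+$ and $v=u-\varphi$. For $k\ge0$ put
$$\alpha(k)=\sup_{s\le t}|\{x\in B_{2L}:v(s,x)>k\}|,\qquad w=(v-k)_+\mathbf 1_{B_{2L}},\qquad z=(k-v)_+.$$
The function $w$ vanishes outside $B_L$, and $w(0)=0$. It belongs to $\mathcal F$, since $\mathcal F$ contains Lipschitz cutoffs and is stable under multiplication by them. For $s>0$,
$$\tfrac12\tfrac d{ds}\|w\|_2^2=-\mathcal E^r(u,w).$$

Jumps have length less than $\Lambda$, so only points of $B_{2L}$ contribute to $\mathcal E^r(u,w)$. On that ball $u=\varphi+k+w-z$ and $wz=0$. Hence, for $\rho\le r$,
$$\mathcal E_\rho(u,w)=\mathcal E_\rho(w,w)+\iint w(x)\big[z(y)+\varphi(x)-\varphi(y)\big]J_\rho(x,y)\,dy\,dx.\tag{4.1}$$
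When $a>0$, we also have $\nabla u=\nabla w+\nabla\varphi$ on $\{w>0\}$. Dropping $z$, we obtain for every $r'\le r$
$$\mathcal E^{r'}(u,w)\ge\mathcal E^{r'}(w,w)+\mathcal E^{r'}(\varphi,w)\ge\tfrac12\mathcal E^{r'}(w,w)-CV(r')\,\alpha(k).\tag{4.2}$$
The last step is the Cauchy–Schwarz inequality, restricted to pairs with at least one point in $\{w>0\}$. It uses that $\varphi$ is 1-Lipschitz. All constants in the next two steps are independent of $L$.

*Step 1: reaching unit volume.* Take $r'=r$ in (4.2). Since $tV(r)\le1$, we get $\|w\|_2^2\le C\alpha(k)$. By Chebyshev's inequality, $\alpha(k+C')\le\alpha(k)/2$ for a constant $C'$. As $\alpha(0)\le|B_L|$, there is $k_0\le C\log L$ with
$$\alpha(k_0)\le\eta:=\tfrac12|B_{1/(2\Lambda)}|.$$

*Step 2: passing through all smaller scales.* Put $\rho_n=2^{-n}$ and $k_{n+1}=k_n+D\rho_n$, with $D$ to be chosen. We prove by induction that
$$\alpha(k_n)\le\eta\rho_n^d.\tag{4.3}$$
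Assume (4.3) for the indices $0,\dots,n$, and take $k=k_n$.

Consider $\rho$ with $\rho_n<\rho\le r$. Choose $i<n$ with $\rho_{i+1}<\rho\le\rho_i$. For $x\in B_L$, the ball $B(x,\rho/\Lambda)$ has measure at least $2\eta\rho_i^d$. By (4.3), $v\le k_i$ on at least half of this ball, and there $z\ge k_n-k_i\ge D\rho$. By (2.4),
$$\int\big[z(y)+\varphi(x)-\varphi(y)\big]J_\rho(x,y)\,dy\ge\tfrac12D\Lambda^{-d-1}\rho-\Lambda^{d+2}\rho .$$
This is nonnegative if $D\ge2\Lambda^{2d+3}$. Then (4.1) gives $\mathcal E_\rho(u,w)\ge0$ for every such $\rho$.

Consequently $\mathcal E^r(u,w)\ge\mathcal E^{r'}(u,w)$, where $r'=r\wedge\rho_n$. Apply (4.2), and then (2.6) with $\ell=\rho_n$:
$$\tfrac d{ds}\|w\|_2^2\le V(r')\big(C\alpha(k_n)-c\rho_n^{-2}\|w\|_2^2\big).$$
Since $w(0)=0$, this gives $\|w\|_2^2\le C\rho_n^2\,\alpha(k_n)$, whatever the value of $V(r')\ge0$. Chebyshev's inequality now yields $\alpha(k_{n+1})\le CD^{-2}\alpha(k_n)$. Choosing $D$ so that also $CD^{-2}\le2^{-d}$ completes the induction.

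Letting $n\to\infty$, we find $v\le k_0+2D$ on $B_{2L}$. Thus $u\le1+2D+C\log L$ on $B_1$. For large $L$ this is at most $L/e$, and the claim is proved.

Now suppose that $u\le1$ everywhere and that $u(0)\le0$ outside $E$. Apply the claim to multiples of $u$, on balls with arbitrary centres. By induction, $u(s)\le e^{-n}$ on $\{\operatorname{dist}(\cdot,E)>2Ln\}$ for $s\le t$.

Taking $u=P^r_s\mathbf 1_E$ proves the estimate for bounded $E$. Monotone convergence gives it for all $E$.

Taking $u=1-P^r_s\mathbf 1_{B_R}$ and letting $R\to\infty$ gives $P^r_t1=1$. This holds for every $t$, because $\ell$ may be taken arbitrarily large. Finally, $P_t1\ge Q^r_t1\ge e^{-CtN(r)}$, which tends to 1 as $r\to\infty$. ∎

### 4.2 Large deviations

**Lemma 4.** *There is a constant $C_0$ such that, for $r_0>0$, $r\le r_0$ and $s\le t$,*
$$P^r_s\mathbf 1_E\le C\,\Pi(t,r_0)^2\qquad\text{on }\{\operatorname{dist}(\cdot,E)\ge C_0r_0\}.$$

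*Proof.* Write $\Pi(t,r_0)=e^{-M}$. We may assume $M>2$. For integers $1\le n<M$, the definition of $\Pi$ gives $q(t/n,r_0/n)\le e^{1-M/n}<1$. Therefore
$$tK(r_0/n)<n,\qquad t(r_0/n)^dj(r_0/n)\le ne^{1-M/n}.\tag{4.4}$$
Let $n_0$ be a power of 2 with $M/2\le n_0<M$. For a small constant $\lambda>0$, put
$$\ell=r_0/n_0,\qquad r'=r\wedge\ell,\qquad\omega=\exp(-\lambda\operatorname{dist}(\cdot,E)/\ell).$$

For every point $x_0$ we have $\omega\le\omega(x_0)\sum_{k\ge0}e^{\lambda(k+1)}\mathbf 1_{\{|\cdot-x_0|\ge k\ell\}}$. By (4.4) and (2.2), $(t/n_0)V(r')\le\ell^2$. If $\lambda$ is small, Lemma 3 therefore gives $P^{r'}_s\omega\le C_1\omega$ on $B(x_0,\ell)$ for $s\le t/n_0$, with $C_1\ge1$. Since $x_0$ is arbitrary, iteration gives
$$P^{r'}_s\omega\le C_1^{\,1+n_0s/t}\,\omega\qquad(s>0).$$

Next, $m((\rho,2\rho])\le|B_{2\rho}|\,j(\rho)$. Split $(\ell,r_0]$ into dyadic intervals, and assume $2\Lambda\lambda\le1$. By (2.4) and (4.4), $(J^r-J^{r'})\omega\le\beta\omega$, where
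$$t\beta\le C\sum_{n=2,4,8,\dots,n_0}t(r_0/n)^dj(r_0/n)\,e^{2\Lambda\lambda M/n}\le C\sum_{n=2,4,8,\dots,n_0}n\le CM.$$

The generator of $P^r$ is that of $P^{r'}$, plus the integral operator $J^r-J^{r'}$, minus a nonnegative bounded function. So the Dyson series gives, for $s\le t$,
$$P^r_s\omega\le C_1^{1+n_0}\sum_{k\ge0}\frac{(C_1\beta t)^k}{k!}\,\omega\le e^{CM}\omega.$$
We have $\mathbf 1_E\le\omega$. At distance at least $C_0r_0$ from $E$ we have $\omega\le e^{-\lambda C_0M/2}$. Taking $C_0$ large finishes the proof. ∎

## 5. The upper bounds in Theorem A

Fix $t,r_0>0$ and put $\Delta=(C_0\vee\Lambda)r_0$. Let $E,E'$ be sets at distance at least $4\Delta$. We prove that, for a constant $\delta\in(0,1]$,
$$p_t\le C\Phi\ \text{ on }E\times E',\qquad\text{where }\Phi=\sup_{r\ge r_0}r^{-d}e^{-\delta th(r)}\Pi(t,r).\tag{5.1}$$

This suffices. Lemma 1(b), with $b=1$ and $\beta=\delta$, gives $\Phi\le CF(\delta t,\varepsilon r_0)$. Lemma 1(a) gives $\Phi\le C\rho^{-d}\Pi(t,\rho)$ for every $\rho\le\varepsilon r_0$. Taking rational $r_0$ and countably many pairs of balls $E,E'$ then yields both upper bounds.

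### 5.1 One dyadic scale

Put $\sigma(r)=(r^2+tV(r))^{1/2}$ and
$$\tau(r)=\sup\big\{\|\mathbf 1_DP^\rho_s\mathbf 1_{D'}\|_\infty:\ \rho\le r,\ s\le t,\ \operatorname{dist}(D,D')\ge\Delta\big\}.$$
By symmetry, $\tau(r)$ bounds the norms of the operators $f\mapsto\mathbf 1_DP_s^\rho(\mathbf 1_{D'}f)$ on both $L^\infty$ and $L^1$.

For $r\le r_0$, Lemma 3 gives $\tau(r)\le Ce^{-cr_0/\sigma(r)}$, and Lemma 4 gives $\tau(r)\le C\Pi(t,r_0)^2$. The geometric mean of these bounds yields
$$\sigma(r)^{-d}\tau(r)\le Cr_0^{-d}\,\Pi(t,r_0)\qquad(r\le r_0).\tag{5.2}$$

For $i\in\mathbb Z$ put
$$r_i=2^ir_0,\quad\sigma_i=\sigma(r_i),\quad\mu_i=m((r_{i-1},r_i]),\quad I_i=[\,tN(r_i),\,tN(r_{i-1})).$$
The intervals $I_i$ are disjoint and have lengths $t\mu_i$. Let $\tau_i=\tau(r_i)$ for $i\le0$, and $\tau_i=1$ for $i\ge1$. We claim that, on $E\times E'$, the kernel of $Q^{r_i}_t-Q^{r_{i-1}}_t$ is at most
$$Cw_i\,\sigma_i^{-d}\tau_i,\qquad\text{where } w_i=\int_{I_i}e^{-2\delta\theta}\,d\theta.\tag{5.3}$$

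Let $U$ be the operator with kernel $r_i^{-d}\mathbf 1_{\{|x-y|<\Lambda r_i\}}$. By (2.7) and (2.8),
$$Q^{r_i}_t-Q^{r_{i-1}}_t\le C\mu_i\int_0^te^{-c\theta(s)}\,P^{r_{i-1}}_sUP^{r_i}_{t-s}\,ds,\qquad\theta(s)=tN(r_i)+s\mu_i.\tag{5.4}$$

Suppose first that $s\ge t/2$. Let $f\ge0$ be supported in $E'$, with $\|f\|_1=1$. Put
$$S=P^{r_{i-1}}_{s/2},\qquad f_1=P^{r_i}_{t-s}f,\qquad f_2=Uf_1,\qquad f_3=Sf_2.$$
Then $\|f_2\|_{(r_i)}\le C$. By Lemma 2, $\|Sf_3\|_\infty\le\|f_3\|_\infty\le C\sigma_{i-1}^{-d}$.

If $i\le0$, we can improve this bound on $E$. Let $E_k=\{\operatorname{dist}(\cdot,E')<k\Delta\}$. The range of $U$ is at most $\Delta$, so we obtain successively
$$\|\mathbf 1_{E_1^c}f_1\|_1\le\tau_i,\qquad\|\mathbf 1_{E_2^c}f_2\|_{(r_i)}\le C\tau_i,\qquad\|\mathbf 1_{E_3^c}f_3\|_{(r_i)}\le C\tau_i.$$
Since $\operatorname{dist}(E,E_3)\ge\Delta$, a second use of Lemma 2 gives, on $E$,
$$Sf_3=S(\mathbf 1_{E_3}f_3)+S(\mathbf 1_{E_3^c}f_3)\le\tau_i\|f_3\|_\infty+C\sigma_{i-1}^{-d}\tau_i\le C\sigma_{i-1}^{-d}\tau_i.$$

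So for every $i$ and $s\ge t/2$, the kernel of $P^{r_{i-1}}_sUP^{r_i}_{t-s}$ is at most $C\sigma_{i-1}^{-d}\tau_i$ on $E\times E'$. For these $s$ we also have
$$\sigma_i^2\le4\sigma_{i-1}^2(1+t\mu_i)\le8\sigma_{i-1}^2(1+\theta(s)).$$
For $s<t/2$, the same argument applied to the adjoint operator gives the bound $C\sigma_i^{-d}\tau_i$.

In both cases the kernel is at most $C(1+\theta(s))^{d/2}\sigma_i^{-d}\tau_i$. Substituting $\theta=\theta(s)$ in (5.4) proves (5.3) for a small constant $\delta$.

If $a>0$ and $N(0)<\infty$, we must also bound $Q^0_t\le e^{-ctN(0)}P^0_{t/2}P^0_{t/2}$. The same argument applies with $S=P^0_{t/2}$ and $f_2=f$. It gives (5.3) for an extra index $i=-\infty$, with $r_i=0$ and $I_i=[tN(0),\infty)$. In all other cases $Q^0_t$ contributes nothing on $E\times E'$.

We have shown that $p_t\le C\sum_iw_i\sigma_i^{-d}\tau_i$ on $E\times E'$.

### 5.2 Summing over scales

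We divide the indices into three classes.

*Class 1: $tV(r_i)\ge(r_i\vee r_0)^2$.* Put $r=\sqrt{tV(r_i)}\ge r_i\vee r_0$. By (2.2), $tK(r)\ge1$, so $\Pi(t,r)=1/e$. Also $th(r)\le1+tN(r_i)$. Since $\sigma_i\ge r$,
$$\sigma_i^{-d}\tau_i\le C\Phi\,e^{\delta tN(r_i)}.\tag{5.5}$$

*Class 2: $i\le0$ and $tV(r_i)<r_0^2$.* By (2.2), $th(r_0)\le1+tN(r_i)$. So (5.2) gives (5.5) again.

The intervals $I_i$ are disjoint, and $tN(r_i)\le\theta$ on $I_i$. These two classes therefore contribute at most $C\Phi\int_0^\infty e^{-\delta\theta}d\theta$.

*Class 3: $i\ge1$ and $tV(r_i)<r_i^2$.* Group these indices according to the value $l=\lfloor tN(r_i)\rfloor$. In a nonempty group, let $i$ be the smallest index and put $r=r_{i-1}\ge r_0$. Then $th(r)\le l+5$ by (2.2).

The contribution of the group is at most $r^{-d}\int_l^\infty e^{-2\delta\theta}d\theta$. It is also at most
$$e^{-2\delta l}\,t\sum_{k\ge i}\mu_kr_k^{-d}\le|B_1|\,e^{-2\delta l}\,tj(r).$$
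The term $n=1$ shows that $1\wedge tr^dj(r)\le e\,\Pi(t,r)$. So the contribution is at most
$$Ce^{-2\delta l}\,r^{-d}\,\Pi(t,r)\le Ce^{-\delta l}\,\Phi.$$
Summing over $l\ge0$ proves (5.1). ∎

## 6. The lower bounds in Theorem A

### 6.1 Diffusive steps

**Lemma 5.** *There is a constant $T\ge1$ with the following property. Let $r>0$ and $sV(r)\ge Tr^2$. If $f,g\ge0$ are supported in the same ball of radius $r$, then*
$$\langle P^r_sf,g\rangle\ge cr^{-d}e^{-CsV(r)/r^2}\,\|f\|_1\|g\|_1.$$

*Proof.* By scaling and translation, assume that $r=1$, $V(1)=1$ and the ball is $B_1$. We may assume that $f,g$ are bounded and have integral 1. Put $u(s)=P^1_sf$.

By Lemma 2 and symmetry, there is a constant $T_0\ge1$ such that $\int_Eu(s)\le1/4$ whenever $|E|\le1$ and $s\ge T_0$. By Lemma 3, there is a constant $L$ such that $\int_{B_L}u(s)\ge3/4$ for $s\le4T_0$.

Let $\kappa=1/(4|B_L|)$. For $T_0\le s\le4T_0$, the set $\{x\in B_L:u(s,x)\ge\kappa\}$ then carries mass at least $1/2$. Hence
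$$|\{x\in B_L:u(s,x)\ge\kappa\}|\ge1\qquad(T_0\le s\le4T_0).\tag{6.1}$$

Let $\omega(x)=2^{-d}e^{-\sum_i|x_i|}$. This probability density satisfies the Poincaré inequality $\operatorname{Var}_\omega v\le4\int|\nabla v|^2\omega$ [BGL, §§4.3–4.4]. If $v_\rho$ is a standard mollification of a bounded function $v$ at scale $\rho$, then
$$|v-v_\rho|^2(x)+\rho^2|\nabla v_\rho|^2(x)\le C\rho^{-d}\int_{B(x,\rho)}(v(x)-v(y))^2dy.$$
Apply the Poincaré inequality to $v_{\rho/\Lambda}$ and use (2.4). This gives
$$\rho^2\operatorname{Var}_\omega v\le C\iint(v(x)-v(y))^2\,\omega(x)J_\rho(x,y)\,dx\,dy\qquad(0<\rho\le1).\tag{6.2}$$

For $\epsilon>0$, let $W=u+\epsilon$, $v=\log W$ and $G(s)=\int v\,\omega$. Then $\omega/W\in\mathcal F$ and $G'=-\mathcal E^1(u,\omega/W)$.

For $|x-y|<\Lambda$, put $\zeta=v(y)-v(x)$ and $\beta=\frac12\log(\omega(y)/\omega(x))$. Then $|\beta|\le C|x-y|$, and
$$\begin{aligned}-(W(x)-W(y))\Big(\frac{\omega(x)}{W(x)}-\frac{\omega(y)}{W(y)}\Big)&=2\sqrt{\omega(x)\omega(y)}\,\big[\cosh(\zeta-\beta)-\cosh\beta\big]\\&\ge\omega(x)\big(c\zeta^2-C|x-y|^2\big).\end{aligned}$$
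Here we used $\cosh(\zeta-\beta)\ge1+\zeta^2/4-\beta^2/2$. Similarly,
$$-A\nabla u\cdot\nabla(\omega/W)\ge a\,\omega\,(c|\nabla v|^2-C).$$
Integrate these inequalities, and use the two Poincaré inequalities and $V(1)=1$. Together with (6.1), this gives
$$G'\ge c\operatorname{Var}_\omega v-C\ge c\,(\log\kappa-G)_+^2-C\qquad\text{on }[T_0,4T_0].$$

Thus $Y=\log\kappa-G$ satisfies $Y'\le-cY^2/2$ whenever $Y$ exceeds a fixed constant. It follows that $G\ge-C$ on $[2T_0,4T_0]$, whatever the value of $G(T_0)$.

The same holds with $g$ in place of $f$. By Jensen's inequality,
$$\int(P^1_sf+\epsilon)(P^1_sg+\epsilon)\,\omega\ge e^{-2C}\qquad(2T_0\le s\le4T_0).$$
Let $\epsilon\to0$ and put $T=4T_0$. Since $\omega\le1$, we get $\langle P^1_sf,g\rangle\ge c$ for $s\in[T,2T]$. Equivalently, $P^1_sk\ge c\,\mathbf 1_{B_1}\int_{B_1}k$ for all $k\ge0$ and such $s$.

For general $s\ge T$, iterate this inequality over $\lfloor s/T\rfloor$ equal time intervals. ∎

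### 6.2 A single step

**Lemma 6.** *There is a constant $\varepsilon_0\in(0,1)$ such that, for all $s,\ell>0$,*
$$p_s(x,y)\ge c\,\ell^{-d}\,q(s,\ell)\,e^{-Csh(\ell)}\qquad\text{for }|x-y|<\varepsilon_0\ell.$$

*Proof.* Let $B=B(x_0,\rho)$ and $B'=B(x_0,L\rho)$. For a large constant $L$, Lemma 3 gives $P^\rho_u\mathbf 1_{B'}\ge1/2$ on $B$ when $uV(\rho)\le T\rho^2$. For larger $u$ we use Lemma 5. By (2.7) and (2.2), in both cases
$$Q^\rho_u\mathbf 1_{B'}\ge ce^{-Cuh(\rho)}\quad\text{on }B.$$

Given $r>0$, take $\rho=r/(2\Lambda L)$. By (2.4), $J-J^\rho\ge j(r)/\Lambda$ on $B'\times B'$. For $f,g\ge0$ supported in $B$, (2.8) therefore gives
$$\langle P_sf,g\rangle\ge\frac{j(r)}\Lambda\int_0^s\langle f,Q^\rho_{s-u}\mathbf 1_{B'}\rangle\,\langle g,Q^\rho_u\mathbf 1_{B'}\rangle\,du.$$
Testing with functions of disjoint supports, we conclude that
$$p_s(x,y)\ge c\,sj(r)\,e^{-Csh(r)}\qquad\text{for }|x-y|<r/(2\Lambda L).\tag{6.3}$$

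Now take $r=\ell/\sqrt{2T}$. If $sV(r)\ge\ell^2/2=Tr^2$, the lemma follows from Lemma 5, (2.7) and $P_s\ge Q^r_s$.

Otherwise we have $q(s,\ell)\le Cs\ell^dj(r)$. This is clear if $sK(\ell)<1$, and it follows from (2.3) if $sK(\ell)\ge1$. The lemma then follows from (6.3). ∎

### 6.3 Chaining

Let $|x-y|\le\varepsilon_0r/2$, let $n\ge1$ and put $\ell=r/n$. Divide the segment from $x$ to $y$ into $n$ equal parts. In the Chapman–Kolmogorov inequality, integrate over balls of radius $\varepsilon_0\ell/4$ around the intermediate points. Lemma 6 gives
$$p_t(x,y)\ge r^{-d}\,q(t/n,r/n)^n\exp\big(-C_1n-C_1th(r/n)\big)\tag{6.4}$$
for a constant $C_1\ge1$.

Put $b=9C_1$, and choose $n$ to attain the supremum in $\Pi_b(t,r)$. Then $tK(r/k)<k$ for every $k<n$, since otherwise the $k$-th term would be larger than the $n$-th.

Choose the integer $l\ge0$ with $2^{l-1}<n\le2^l$. By the last inequality of (2.1),
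$$th(r/n)\le th(r)+4\sum_{0\le i<l}tK(r/2^i)\le th(r)+8n.$$
So (6.4) gives
$$p_t(x,y)\ge r^{-d}e^{-bth(r)}\,\Pi_b(t,r)\qquad\text{for }|x-y|\le\varepsilon_0r/2.$$

Apply Lemma 1(b) at time $bt$, with $\beta=1$ and $\delta=1/b$. For every $r>0$ we obtain
$$p_t(x,y)\ge c\,r^{-d}e^{-bth(r)}\,\Pi(bt,r)\qquad\text{for }|x-y|\le\varepsilon\varepsilon_0r/2.$$

For each rational $R'>0$, choose $r\ge R'$ attaining at least half of the supremum $F(bt,R')$. This involves only countably many null sets. Since $F$ is nonincreasing in its second variable, the lower bound in (1.1) follows, with $c_2=b$ and $c_3\ge1$.

Taking $r=c_3R$ in the supremum gives the lower bound in (1.2). Theorem A is proved. ∎

## 7. Proof of Theorem C

Under the hypothesis of the theorem, $h$ is a decreasing bijection of $(0,\infty)$, and $p_s(x,\cdot)$ is a probability density.

**Tails.** By (2.1), $q(s/n,r/n)\le CnsK(r)$. Hence
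$$\Pi(s,r)\le CsK(r).\tag{7.1}$$
By (1.2) and (2.1), it follows that
$$\int_{|z-x|>\rho}p_s(x,z)\,dz\le Csh(\rho).\tag{7.2}$$

**Overlap.** Fix $r>0$. Put $\ell_0=2r/\varepsilon_0$ and $s=2/h(\ell_0)$, so that $s\le C_2/h(r)$ for a constant $C_2$. Let $|x-y|\le r$. With $\ell(z)=2(r\vee|z-x|)/\varepsilon_0$, Lemma 6 gives
$$p_s(x,z)\wedge p_s(y,z)\ge c\,\ell(z)^{-d}q(s,\ell(z)).$$

If $K(\ell_0)\ge h(\ell_0)/2$, the right side is at least $cr^{-d}$ on $B(x,r)$. Otherwise $s\int_{|z|>\ell_0}j(|z|)\,dz\ge1$, and the right side is at least $c\,sj(\ell(z))$ by (2.1). In both cases
$$\int p_s(x,z)\wedge p_s(y,z)\,dz\ge c_0\tag{7.3}$$
for a constant $c_0\in(0,1/2]$.

**Induction.** We may assume $0\le f\le1$. Put $u_t=P_tf$ and $D=2C_2$. We prove by induction on $k$ that, for every $t>0$,
$$|u_t(x)-u_t(y)|\le\Big(2^k\wedge\frac{t\,h(|x-y|)}D\Big)^{-\gamma}\quad\text{a.e.}\tag{7.4}$$
This is trivial for $k=0$. Assume it for $k$. Fix $t,r$ such that $\lambda:=th(r)/D$ lies in $[1,2^{k+1}]$. By the continuity of $h$, it suffices to show that $|u_t(x)-u_t(y)|\le\lambda^{-\gamma}$ for almost all pairs with $|x-y|\le r$.

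Take $s$ as above, so that $s\le t/2$. By (7.3), we can remove a common part of mass $c_0$ from $p_s(x,\cdot)$ and $p_s(y,\cdot)$. Let $\Gamma(dz,dw)$ be the product of the two remainders, divided by $1-c_0$. It is absolutely continuous and has mass $1-c_0$, and
$$u_t(x)-u_t(y)=\int\big(u_{t-s}(z)-u_{t-s}(w)\big)\,d\Gamma.$$

Put $Y=h(r)/h(|z-w|)$. For $v\ge9$, define $\rho$ by $h(\rho)=h(r)/v$; then $\rho\ge3r$. If $Y>v$, then $|z-x|>\rho/3$ or $|w-y|>\rho/3$. By (7.2), we get $\Gamma(Y>v)\le C/v$, and after increasing $C$ this holds for all $v\ge1$.

The induction hypothesis now gives
$$|u_t(x)-u_t(y)|\le\lambda^{-\gamma}\,2^\gamma\int(1\vee Y)^\gamma\,d\Gamma\le\lambda^{-\gamma}\,2^\gamma\Big(1-c_0+\frac{C\gamma}{1-\gamma}\Big).$$
For small $\gamma=\gamma(d,\Lambda)$, the right side is at most $\lambda^{-\gamma}$. This proves (7.4).

Letting $k\to\infty$ gives the stated bound almost everywhere. The mollifications of $u_t$ then converge uniformly to the required continuous version. ∎

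## 8. Explicit forms

In this section $R=|x-y|$, and constants may also depend on the constant $D$ in the hypotheses.

**Doubling kernels.** Suppose $j(r)\le Dj(2r)$ for all $r$. Let
$$\mathbf n(t,r)=\min\{n\ge1:tK(r/n)\ge n\},\qquad\min\emptyset=\infty.$$
In the definition of $\Pi$, the terms with $n\ge\mathbf n$ have maximum $e^{-\mathbf n}$. By doubling, a term with $n<\mathbf n$ is at most $Ce^{-n}n^C(1\wedge tr^dj(r))$. Hence
$$\Pi(t,r)\asymp(1\wedge tr^dj(r))+e^{-\mathbf n(t,r)}.$$
For $th(R)\le1$, (1.2) becomes
$$c\big(tj(R)+R^{-d}e^{-\mathbf n(t,c_8R)}\big)\le p_t(x,y)\le C\big(tj(R)+R^{-d}e^{-\mathbf n(t,c_{10}R)}\big).$$
This is the structure found in [Mi] and [BKKL]: a single-jump term plus a diffusive term. It requires no lower scaling condition.

**Order below two, including order zero.** Suppose $K(r)\le Dr^dj(r)$ for all $r$. By (7.1) and the term $n=1$, we have $\Pi(t,r)\asymp1\wedge tr^dj(r)$. Therefore
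$$F(t,R)\asymp\sup_{r\ge R}\ e^{-th(r)}\big(r^{-d}\wedge tj(r)\big).$$

For example, let $a=0$, and let $J$ be any measurable symmetric kernel comparable to $R^{-d}(1+R)^{-\alpha}$, where $0<\alpha<2$. This is the measurable-coefficient version of the geometric stable process, a case explicitly excluded in [Mi]. Here $h(r)\asymp1+\log(1/r)$ for $r\le1$, and (1.1) gives
$$c\,t\,|x-y|^{-d+Ct}\le p_t(x,y)\le C\,t\,|x-y|^{-d+ct}\qquad(t\le1,\ |x-y|\le1).$$
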